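\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\eps{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Generic Yang--Mills bubbles]{Instability of non-instanton bubbling for the Yang--Mills equation on $\R^{4+1}$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a residual set of finite energy data, of any size and in any topological class, every soliton which bubbles off a solution of the hyperbolic Yang--Mills equation on $\R^{4+1}$, in finite or infinite time, is a stable critical point of the energy. For the groups $SU(2)$ and $SU(3)$, a generic solution therefore either scatters or bubbles off an instanton, and it never bubbles off anything else.
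\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset U(m)$ be a compact Lie group, with Lie algebra $\mathfrak g$ and inner product $\la\xi,\eta\ra=\mathrm{Re}\,\mathrm{tr}(\xi\eta^*)$. We study the Yang--Mills equation on $\R^{4+1}$,
\begin{equation}\label{eq:YM}
D^\alpha F_{\alpha\beta}=0,\qquad F=dA+A\wedge A,\qquad D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,],
\end{equation}
for a $\mathfrak g$-valued one-form $A$, without symmetry assumptions. The conserved energy $\frac12\int|F|^2dx$, where $|F|^2=\sum_{\alpha<\beta}|F_{\alpha\beta}|^2$, is invariant under the scaling $A\mapsto\lambda A(\lambda t,\lambda x)$, so the problem is energy critical.

The data are $\bu=(a_j,e_j)=(A_j,F_{0j})|_{t=0}$, subject to the Gauss law $D_je_j=0$. Let $\cH$ be the set of finite energy data with $a\in H^1_{\loc}$. Convergence in $\cH$ means convergence of $a$ in $H^1_{\loc}$ and of $F$ in $L^2$. This is a separable, completely metrizable space in which smooth data are dense.\footnote{Mollify $(a,e)$ with a partition of unity to get $(a',e')$, and restore the Gauss law by subtracting a covariant gradient from $e'$. By the Kato and Sobolev inequalities this gradient is $O(\|e-e'\|_{L^2}+\|a-a'\|_{L^4}\|e\|_{L^2})$ in $L^2$.}

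A {\it soliton} $Q$ is a Lorentz transform, with velocity $|\ell|<1$, of a non-flat finite energy solution $Q_0$ of the elliptic Yang--Mills equation on $\R^4$. We call it {\it stable} if the second variation of the energy at $Q_0$ is non-negative on $C_c^\infty$, and {\it unstable} otherwise. By \cite{U1}, $Q_0$ extends to a smooth Yang--Mills connection on $S^4$. Since points have zero capacity, our notion of stability is the same as weak stability on $S^4$. The {\it instantons}, by which we mean the self-dual and anti-self-dual connections, are stable. Bourguignon and Lawson \cite{BL} showed that for $G=SU(2)$ or $SU(3)$ every weakly stable Yang--Mills connection on $S^4$ is an instanton. There are, however, many other solitons, already for $SU(2)$; see Sibner--Sibner--Uhlenbeck \cite{SSU} and Sadun--Segert \cite{SS}.

Small energy solutions are global by Krieger--Tataru \cite{KT}. Finite time blow up through concentration of an instanton was constructed by Krieger--Schlag--Tataru \cite{KST} and Rapha\"el--Rodnianski \cite{RR}. The general large data theory is due to Oh and Tataru \cite{OT1}, \cite{OT2}, and we use it in the following form.

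\smallskip
{\it (W) Well-posedness, \cite{OT1}.} Each $\bu\in\cH$ has a maximal solution on $[0,T_+(\bu))$ in the gauge $A_0=0$, which stays in $\cH$ and is smooth if $\bu$ is. The function $T_+$ is lower semicontinuous, and $(A_j,F)(t)\in L^2_{\loc}\times L^2$ depends continuously on $(t,\bu)$ for $t<T_+(\bu)$.

\smallskip
{\it (D) Dichotomy, \cite{OT2}.} Either the solution is global and scatters, or there are a soliton $Q$, times $t_n\to T_+$, points $x_n$ and scales $r_n=o(t_n)$ such that, after gauge transformations,
\[
r_nA(t_n+r_nt,x_n+r_nx)\longrightarrow Q\quad\text{in }H^1_{\loc}([-\tfrac12,\tfrac12]\times\R^4).
\]

The dichotomy does not say which solitons occur. Lawrie and Oh \cite[Section 3]{LO} raised the question whether non-minimal Yang--Mills connections can be produced dynamically as bubbles. For the scalar critical wave equation, the dynamics near non-minimal solitons can be complicated enough to violate the usual form of soliton resolution \cite{CHS}. We show that for \eqref{eq:YM} unstable solitons are generically absent.

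We use a generous notion of bubble. A soliton $Q$ is a {\it bubble of} $\bu\in\cH$ if there are smooth data $\bu_n\to\bu$, times $t_n<T_+(\bu_n)$ with $t_n\to T_+(\bu)$, points $x_n$ and scales $r_n=o(t_n)$ with the following property: the solutions with data $\bu_n$, rescaled as in (D) and put in suitable smooth gauges, satisfy
\begin{equation}\label{eq:bubble}
(A_j,F)|_{t=0}\longrightarrow (Q_j,F_Q)|_{t=0}\quad\text{in }L^2_{\loc}(\R^4).
\end{equation}
Every limit in (D) is a bubble in this sense. Indeed, along a subsequence the convergence holds on almost every time slice. On such a slice the gauge transformations lie in $W^{1,4}_{\loc}(\R^4;G)$, so they can be approximated by smooth ones. One then approximates $\bu$ using (W).

\begin{thm}\label{thm:main}
There is a dense $G_\delta$ set $\cG\subset\cH$ such that every bubble of every $\bu\in\cG$ is stable, whether $T_+(\bu)$ is finite or infinite.

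In particular, let $G=SU(2)$ or $SU(3)$ and $\bu\in\cG$. Then all bubbles of $\bu$ are Lorentz transforms of instantons, and the solution either scatters or bubbles off such an instanton in the sense of (D).
\end{thm}

\begin{rem}
An exceptional set is unavoidable, since each soliton is a bubble of itself at $t=+\infty$. We do not decide whether exceptional solutions can concentrate an unstable soliton in finite time. We also make no claim for topologies stronger than that of $\cH$.
\end{rem}

To our knowledge, this is the first restriction on the bubbles of generic large solutions of \eqref{eq:YM}. It is a hyperbolic counterpart of the theory of generic singularities of mean curvature flow \cite{CM}, \cite{CCMS}, where perturbations of the initial data are controlled by the maximum principle. No such tool is available here.

The closest results for wave equations concern scalar models. Krieger and Nahas \cite{KN} proved that certain explicit type II blow up solutions of the quintic wave equation are unstable in the energy topology. Jia, Liu, Schlag and Xu \cite{JLSX} showed, for a defocusing equation with potential, that scattering to an unstable steady state is non-generic. Both works start from a description of the solution at all late times. We only know the solution locally and along one sequence of times. There may be any number of other bubbles, and $Q_0$ may be degenerate.

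The basic idea of our proof is taken from \cite{KN}. One waits until the bubble is nearly stationary on its own time scale, excites the unstable mode at that late time, and realizes this excitation by a small change of the initial data. An ejection argument in the spirit of \cite{KNS} then turns an arbitrarily small cause into an effect of fixed size.

In \cite{KN} the passage between the two times uses the explicit form of the solution. We instead aim a thin wave at the bubble from just outside its past light cone, a placement reminiscent of \cite{Ch}. The wave is followed through the unknown background by parallel transport along null rays, using only the energy flux; compare \cite{EM}, \cite{KR}. We then show that the ejection emits a fixed amount of energy, which is never reabsorbed. The observation that growing modes must radiate comes from \cite{DKM}, \cite{JLSX}. An unstable bubble thus forces a discontinuity of certain Borel functions on $\cH$, and Baire's theorem concludes the proof.

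\section{Constructing a perturbed solution on $[-T_n,-K]$.}

In this section and the next we fix an unstable soliton $Q$ with velocity $\ell$ and an upper bound $E_0$ for the energies. Implicit constants may depend on both. Write $r=|x|$, $\theta=x/r$, $u=t-r$, $v=t+r$ and $L_\pm=\partial_t\pm\partial_r$. Primed coordinates refer to the rest frame of $Q$, and we put
\[
X=\partial_t+\ell\cdot\nabla,\qquad \varrho=\la x-\ell t\ra\sim\la x'\ra .
\]
Thus $X$ is a multiple of $\partial_{t'}$. By \cite{U1} we have $|F_Q|\lesssim\varrho^{-4}$, and on $r'\geq1$ there is an {\it exterior gauge} in which $Q$ and its derivatives are $O(\varrho^{-3})$. Asymptotic formulas refer to this gauge.

Smooth solutions $A$ will be put in the gauge $A(X)=0$, which can be done without changing the data on a given time slice. Then $h=A-Q$ and $f=F-F_Q$ satisfy
\begin{equation}\label{eq:hf}
f=d_Qh+h\wedge h,\qquad Xh=f(X,\cdot),\qquad |D^\alpha f_{\alpha\beta}|+|d_Af|\lesssim\varrho^{-4}|h| .
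\end{equation}
Let $T[f]$ be the Maxwell stress tensor of $f$, and set
\[
\en=T[f](\partial_t,X)+\varrho^{-3}|h|^2\sim|f|^2+\varrho^{-3}|h|^2,\qquad |f|_\pm^2=T[f](\partial_t,L_\pm).
\]
The quantity $|f|_\pm$ controls all null components of $f$ except the angular part of $f(L_\mp,\cdot)$.

Suppose $\mathcal P=\{t<\varphi(x)\}$, with $\varphi$ $1$-Lipschitz, has bounded time sections $\mathcal P(t)$. Then \eqref{eq:hf} and $X\varrho=0$ give
\begin{equation}\label{eq:energy}
\int_{\mathcal P(t_2)}\en+\text{Flux}\leq\int_{\mathcal P(t_1)}\en+C\int_{t_1}^{t_2}\!\!\int_{\mathcal P(t)}\varrho^{-\frac32}\en .
\end{equation}
The flux through $\partial\mathcal P$ is non-negative. On a cone $t\mp r=\text{const}$ it controls the integral of $|f|^2_\pm+\varrho^{-3}|h|^2$, and on a slice $t'=\text{const}$ that of $\en$. The same argument applies backwards in time. On compact sets it also applies with $Q$ replaced by any smooth solution and $\varrho$ by $1$.

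We first describe the unstable modes. In the following lemma we work in the rest frame, omit the primes, and let $D$, $F$ refer to $Q_0$. Consider the self-adjoint operator on $\mathfrak g$-valued one-forms in $L^2(\R^4)$
\[
(\cL b)_j=-D_iD_ib_j+2[F_{ij},b_i].
\]
Its quadratic form is the second variation plus $\|D_ib_i\|^2_{L^2}$.

\begin{lem}\label{lem:modes}
The negative spectrum of $\cL$ is a finite, non-empty set of eigenvalues. If $\cL Y=-\nu^2Y$ with $\nu>0$ and $Y\neq0$, then $D_iY_i=0$ and
\[
Y=r^{-\frac32}e^{-\nu r}\big(Y^\infty(\theta)+O(r^{-\frac14})\big),\qquad \nabla Y=-\nu\theta\otimes Y+O(r^{-\frac74}e^{-\nu r}),
\]
where $Y^\infty\in C^1(S^3)$, $\theta_iY^\infty_i=0$, and $Y^\infty\not\equiv0$.
\end{lem}

\begin{proof}
Finiteness follows from $|F|\lesssim\la r\ra^{-4}$, the Kato and Hardy inequalities, and Rellich's theorem. Take $b\in C_c^\infty$ with negative second variation, and solve $D_iD_i\xi=D_ib_i$ with $D\xi\in L^2$, $\xi\in L^4$. Then $b-D\xi$ is divergence free and has the same second variation, so $\cL$ has negative spectrum. The divergence of the eigenvalue equation reads $(-D_iD_i+\nu^2)D_jY_j=0$, whence $D_jY_j=0$.

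\smallskip
{\it Asymptotics.} Kato's inequality gives $\Delta|Y|\geq(\nu^2-Cr^{-4})|Y|$. Comparison with $r^{-3/2}e^{-\nu r}$ and elliptic estimates yield $|Y|+|\nabla Y|\lesssim r^{-3/2}e^{-\nu r}$. If $\chi$ is a cutoff to the exterior region, then
\[
H:=(-\Delta+\nu^2)(\chi Y)=O(\la r\ra^{-\frac92}e^{-\nu r}).
\]
Convolve with the fundamental solution, which is $c\,r^{-3/2}e^{-\nu r}(1+O(r^{-1}))$ at infinity, and with its gradient. Sources at $|y|\leq r^{1/4}$ give the stated expansions, with
\[
Y^\infty(\theta)=c\int e^{\nu\theta\cdot y}H(y)\,dy .
\]
This integral and its first derivatives converge absolutely. For the other sources, the factor $e^{-\nu(|x-y|+|y|-|x|)}$ localizes $y$ near the segment $[0,x]$, with cross section of volume $O(\la\min(s,r-s)\ra^{3/2})$ at distance $s$ from $0$. They therefore contribute $O(r^{-2}e^{-\nu r})$. The relation $\theta_iY_i^\infty=0$ follows from $D_iY_i=0$.

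\smallskip
{\it Non-vanishing.} For scalar operators this is a result of Meshkov, see \cite{DKM}. We give a direct argument in the manner of Kato \cite{Ka}. Suppose $Y^\infty\equiv0$, and put
\[
\varphi=p\log\frac r{1+\eps r},\qquad \Psi=e^{\nu r+\varphi}r^{\frac32}Y,\qquad q=2\nu\varphi'+(\varphi')^2-\varphi''.
\]
For fixed $p\geq 1$ and $\eps>0$, the functions $\varphi$, $r^2q$ and $\Psi':=D_r\Psi$ are bounded at infinity, and $\Psi\to0$. If $\eps$ is small in terms of $p$, then for $r\geq1$
\[
(r^2q)'\geq\frac{\nu p}{(1+\eps r)^2}\geq\frac{\nu p}{4r^2},\qquad \frac{p^2}{(1+\eps r)^2}\leq r^2q\lesssim p^2r .
\]
With $D_\theta$ the covariant gradient on the unit sphere, we have
\[
\Psi''-2(\nu+\varphi')\Psi'+q\Psi-r^{-2}D_\theta^*D_\theta\Psi=O(r^{-2}|\Psi|),\qquad [D_r,D_\theta]=O(r^{-3}).
\]
Hence, with norms in $L^2(S^3)$, the quantity $\mathcal F=r^2\|\Psi'\|^2+r^2q\|\Psi\|^2-\|D_\theta\Psi\|^2$ obeys
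\[
\mathcal F'\geq4\nu r^2\|\Psi'\|^2+\frac{\nu p}{4r^2}\|\Psi\|^2-C\|\Psi\|\big(\|\Psi'\|+r^{-3}\|D_\theta\Psi\|\big).
\]
Where $\mathcal F\geq0$ we have $\|D_\theta\Psi\|\lesssim r\|\Psi'\|+pr^{1/2}\|\Psi\|$. At such points $\mathcal F'\geq\nu r^2\|\Psi'\|^2$, provided $p\geq p_0$ and $r\geq r_0$, where $p_0,r_0$ do not depend on $p,\eps$.

By unique continuation we can increase $r_0$ so that $Y\not\equiv0$ on $r=r_0$. Taking $p$ large and then $\eps$ small gives $\mathcal F(r_0)>0$, so $\mathcal F\geq\mathcal F(r_0)$ for $r\geq r_0$. Since $r^2q\|\Psi\|^2\to0$, it follows that $\mathcal F'\geq\frac\nu2\mathcal F$ for large $r$. This contradicts $\mathcal F=O(r^2)$.
\end{proof}

The next lemma carries waves across an arbitrary finite energy background. We identify one-forms on the unit sphere with vectors orthogonal to $\theta$.

\begin{lem}\label{lem:transport}
Let $A$ be a smooth solution on $[t_0,T)$ with energy at most $E_0$, and let $t_0\geq2B\geq2$. Let $\Sigma(t)$ be the shell in which $u$ ranges over a fixed subinterval of $[-B,B]$. On the shell let $\psi(t,u,\theta)$ be a $\mathfrak g$-valued one-form on $S^3$ with $D_{L_+}\psi=0$, and put
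\[
N=\|\psi(t_0)\|_{L^\infty}+\|D_\theta\psi(t_0)\|_{L^2(du\,d\theta)} .
\]
Then $|\psi|$ is constant along the rays, and
\begin{equation}\label{eq:psi}
\|\psi(t)\|_{L^2(du\,d\theta)}+\|D_\theta\psi(t)\|_{L^2(du\,d\theta)}\lesssim N(B\log t)^{\frac12}.
\end{equation}
If $\Phi$ is a two-form with $|D^\alpha\Phi_{\alpha\beta}|+|d_A\Phi|\leq J$, then
\[
P_\Phi(t):=\int_{\Sigma(t)}r^{-\frac32}\la\Phi(L_-,\cdot),\psi\ra\,dx
\]
satisfies, with norms taken over the shell between the times $t_1<t_2$,
\begin{equation}\label{eq:transport}
|P_\Phi(t_2)-P_\Phi(t_1)|\lesssim NB^{\frac12}\Big(t_1^{-\frac13}\big\||\Phi|_+\big\|_{L^2_tL^2_x}+\|J\|_{L^1_tL^2_x}\Big).
\end{equation}
For $\Phi=F$ the right hand side is $O(NBt_1^{-1/3})$.
\end{lem}

\begin{proof}
The energy flux through each cone is at most $E_0$, so $\||F|_+\|_{L^2_tL^2_x}\lesssim B^{1/2}$ on the shell. Let $a,b$ denote coordinate indices on $S^3$. Since $D_{L_+}D_a\psi=[F(L_+,\partial_a),\psi]$ and $dx=r^3du\,d\theta$, we have
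\[
\frac d{dt}\|D_\theta\psi\|_{L^2(du\,d\theta)}\lesssim Nt^{-\frac12}\big\||F|_+\big\|_{L^2(\Sigma(t))}.
\]
Cauchy--Schwarz gives \eqref{eq:psi}. Next, adding the $a$-component of the divergence of $\Phi$ and the $(t,r,a)$-component of $d_A\Phi$, we find
\[
D_{L_+}\big(r^{\frac12}\Phi(L_-,\partial_a)\big)=\tfrac12r^{-\frac12}\Phi(L_+,\partial_a)+r^{\frac12}D_a\Phi_{tr}+r^{-\frac32}D^b\Phi_{ba}+O(r^{\frac32}J).
\]
Pair this with $\psi$, integrate in $du\,d\theta$, and move the angular derivatives onto $\psi$. Only components controlled by $|\Phi|_+$ remain, so
\[
|P_\Phi'(t)|\lesssim Nt^{-1}(B\log t)^{\frac12}\big\||\Phi|_+\big\|_{L^2(\Sigma(t))}+NB^{\frac12}\|J\|_{L^2(\Sigma(t))}.
\]
Integration in $t$ proves \eqref{eq:transport}.
\end{proof}

We now specify the excitation. Fix an eigenfunction $Y$ as in Lemma~\ref{lem:modes}, and put
\[
Z=e^{-\nu t'}Y_j(x')\,dx'^j,\qquad W=d_QZ .
\]
Then $Z$ solves the linearized equation $D_Q^\alpha W_{\alpha\beta}+[Z^\alpha,(F_Q)_{\alpha\beta}]=0$. Pairing with this decaying solution measures the corresponding growing mode of $h$. Lorentz transformations change null covectors by bounded factors, so there is $\mu>0$ with
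\begin{equation}\label{eq:Z}
|Z|+|W|\lesssim\varrho^{-\frac32}e^{-3\mu v}\qquad\text{for }v\geq-1 .
\end{equation}
The current $S_\alpha=\la Z^\beta,f_{\alpha\beta}\ra-\la h^\beta,W_{\alpha\beta}\ra$ satisfies
\begin{equation}\label{eq:S}
\partial^\alpha S_\alpha=\tfrac12\la W^{\alpha\beta},[h_\alpha,h_\beta]\ra-\la Z^\beta,[h^\alpha,f_{\alpha\beta}]\ra .
\end{equation}

Given a small $\sigma>0$ and a cap $I\subset S^3$ of radius $\sigma^{2/3}$, so that $|I|\sim\sigma^2$, we set
\[
R=\sigma^{-10},\quad K=R^{20},\quad p_I(x)=\sup_{\omega\in I}x\cdot\omega,\quad \cD=\{v<R\},\quad \cC=\{t+p_I(x)<0\}.
\]
Note that $\cC\supset\{v<0\}$. Let $\chi(v)$ be a cutoff supported in $[-1,R]$ and equal to $1$ on $[0,R-1]$, and let $\Omega(t)=\int\chi S_0\,dx$. A smooth solution on $[-K,T_+)$ with energy at most $E_0$ is called {\it prepared} if, for some such cap, at time $t=-K$
\begin{equation}\label{eq:prepared}
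\int_{\cD}\en\lesssim\sigma^2,\qquad\|h\|_{L^2(\cD)}\lesssim R,\qquad\int_{\cC\cap\cD}\en\leq e^{-K^2},\qquad\Omega\gtrsim\sigma^2 .
\end{equation}
The implicit constants are those produced by the next proof, and depend only on $Q$ and $E_0$.

\begin{prop}\label{prop:prepare}
Let $A_n$ be smooth solutions on $[-T_n,0]$, $T_n\to\infty$, with energy at most $E_0-1$, which satisfy \eqref{eq:bubble}. Let $\sigma$ be small, and $n$ large in terms of $\sigma$. Then there is $\bv\in\cH$, obtained from the data of $A_n$ at time $-T_n$ by changing only $e$, by $O(\sigma)$ in $L^2$, and a neighborhood $U$ of $\bv$ with the following property. Every solution $A$ with smooth data in $U$ at time $-T_n$ satisfies
\begin{equation}\label{eq:early}
\|F-F_n\|_{L^2(r\leq|t|)}\leq\sigma\qquad\text{for }t\leq-K,\ t<T_+,
\end{equation}
and it is prepared if $T_+>-K$.
\end{prop}

\begin{proof}
By \eqref{eq:energy} backwards in time, $(A_n,F_n)\to(Q,F_Q)$ in $L^2_{\loc}$, locally uniformly in $t\leq0$. We write $o(1)$ for quantities which, for fixed $\sigma$, become arbitrarily small when first $n$ is taken large and then $U$ small.

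Along the incoming ray with direction $\theta$, let $k(\theta)\sim1$ and $\theta'(\theta)$ be the limits of $r'/r$ and $x'/r'$ as $t\to-\infty$. The covector $Y^\infty(\theta')$ annihilates $L_-$, so we can write
\[
k^{-\frac32}e^{-\nu v/k}\,Y^\infty(\theta')=b(v,\theta)+\lambda(v,\theta)\,dv
\]
with $b$ angular. This covector also annihilates $X$, while $Xv\geq1-|\ell|$. Hence $b\neq0$ wherever $Y^\infty(\theta')\neq0$, and there is a fixed cap $I_0$ with $|b|\gtrsim1$ on $[0,1]\times I_0$. For $t=-K$ and $-1\leq v\leq R$ we have $t'+r'=v/k+O(R^2/K)$, so Lemma~\ref{lem:modes} gives
\begin{equation}\label{eq:Zfar}
Z=r^{-\frac32}\big(b+\lambda\,dv+O(R^{-4})\big),\qquad W_{0j}=r^{-\frac32}\big(\partial_vb_j+O(R^{-4})\big).
\end{equation}

\smallskip
{\it (i) The choice of the cap.} There are $\gtrsim\sigma^{-2}$ caps $I\subset I_0$ of radius $\sigma^{2/3}$ whose doubles $2I$ are disjoint. The energy and the fluxes of $A_n$ are bounded, so one of these caps satisfies
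\begin{equation}\label{eq:cap}
\int_{\theta\in2I}|F_n(-T_n)|^2dx+\int_{-T_n}^{-K}\!\!\int_{R\leq v\leq R+1,\ \theta\in2I}|F_n|_-^2\,dx\,dt\lesssim\sigma^2 .
\end{equation}

\smallskip
{\it (ii) The perturbation.} Let $\psi_n$ be obtained from $\chi b$ at time $-K$ by $A_n$-parallel transport along the incoming rays. The time reversed Lemma~\ref{lem:transport} applies to it with $B=R$ and $N\lesssim R^{1/2}$. At time $-T_n$ we add to $e$ the field
\[
\xi=r^{-\frac32}\eta(v)\eta_I(\theta)\psi_n+\xi_r\theta .
\]
Here $\eta,\eta_I\geq0$ are bump functions of height one adapted to $[0,1]$ and $I$, and $\xi_r$ solves
\[
D_r(r^3\xi_r)=r^{\frac12}\eta\,D_\theta^*(\eta_I\psi_n),\qquad\xi_r=0\ \text{ for }r\leq T_n .
\]
Then $D_j\xi_j=0$, so the new datum $\bv$ lies in $\cH$. By \eqref{eq:psi}, $\|\xi_r\|_{L^2}\leq C_\sigma(T_n^{-1}\log T_n)^{1/2}$. Since $|\psi_n|=|b|$ on the support of $\eta\eta_I$, we obtain
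\begin{equation}\label{eq:kick}
\|\xi\|_{L^2}\lesssim\sigma,\qquad\int r^{-\frac32}\la\xi,\psi_n\ra\,dx\gtrsim\sigma^2 .
\end{equation}
The support of $\xi$ lies in $\{\theta\in I,\ r\geq T_n\}$, which is disjoint from $\cC(-T_n)$. By \eqref{eq:energy} relative to $A_n$,
\begin{equation}\label{eq:inside}
\|A-A_n\|_{L^2}+\|F-F_n\|_{L^2}=o(1)\quad\text{on the sections of }\cC\cap\{v<R+1\},
\end{equation}
uniformly for $t\leq-K$, $t<T_+$. This proves \eqref{eq:early}.

Assume from now on that $T_+>-K$. The third bound in \eqref{eq:prepared} follows from \eqref{eq:inside}. The integral curves of $X$ through $\cD(-K)$ lie in $\{v<0\}$ at time $-K-R/(1-|\ell|)$. Integrating $Xh=f(X,\cdot)$ from that time gives the second bound.

\smallskip
{\it (iii) The energy outside $\cC$.} Let $\zeta=\zeta_1(t+p_I(x))\,\zeta_2(v)$, where $\zeta_1$ increases from $0$ to $1$ on $[-1,0]$ and $\zeta_2$ decreases from $1$ to $0$ on $[R,R+1]$. For $t\leq-K$ the support of $\zeta$ lies in $\{\theta\in2I\}$, because $R/K\ll\sigma^{4/3}$. The energy identity reads
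\[
\frac12\int\zeta|F|^2dx\,\Big|_{t=-T_n}^{t=-K}=\mathrm{In}(A)-\mathrm{Out}(A),
\]
where $\mathrm{In}$ is the term containing $\zeta_1'$ and $\mathrm{Out}\geq0$ the term containing $\zeta_2'$.

Apply this first to $A_n$. At time $-K$ its curvature is close to $F_Q$, and $r\geq K-1$ on the support of $\zeta$. Together with \eqref{eq:cap} this gives $\mathrm{In}(A_n)\lesssim\sigma^2$. The term $\mathrm{In}$ only involves the region in \eqref{eq:inside}, so $\mathrm{In}(A)\lesssim\sigma^2$ as well. The identity for $A$, with \eqref{eq:cap} and \eqref{eq:kick}, now gives $\int\zeta|F(-K)|^2dx\lesssim\sigma^2$.

On $\cD\setminus\cC$ at time $-K$ we have $\zeta=1$ and $\varrho\gtrsim K$. The first bound in \eqref{eq:prepared} follows.

\smallskip
{\it (iv) The size of $\Omega(-K)$.} Insert \eqref{eq:Zfar} into the definition of $\Omega$. Up to terms of size $K^{-5/2}$, the field $r^{-3/2}\lambda\theta$ is the gradient of $-r^{-3/2}\int_v^\infty\lambda$. We integrate it by parts and use $|D_jf_{0j}|\lesssim\varrho^{-4}|h|$.

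In the term containing $\partial_vb=\partial_rb$ we integrate by parts in $r$. We then use $f=d_Qh+h\wedge h$ to express the radial derivative of the angular part of $h$, and move the resulting angular derivative of $h(\partial_r)$ onto $b$.

In these operations the linear errors are $O(K^{-1}R^{3/2})$ and the quadratic ones are $O(K^{-3/2}R^2)$. Terms containing $\chi'$ are exponentially small. Hence
\[
\Omega(-K)=\int r^{-\frac32}\la(F-F_n)(L_+,\cdot),\chi b\ra\,dx+O(R^{-1}).
\]
Let $\psi$ be the $A$-parallel transport of $\chi b$. It also has $N\lesssim R^{1/2}$, since $\|rh\|_{L^2(dv\,d\theta)}\lesssim K^{-1/2}R$ at time $-K$. Applying Lemma~\ref{lem:transport} to $A$ and to $A_n$, we get
\begin{equation}\label{eq:Omega}
\Omega(-K)=\int_{t=-T_n}r^{-\frac32}\big(\la F(L_+,\cdot),\psi\ra-\la F_n(L_+,\cdot),\psi_n\ra\big)\,dx+O(R^{-1}).
\end{equation}

It remains to compare $\psi$ with $\psi_n$. For $v_0\in[-1,0]$, replace the ray $(v,\theta)$ by the path which runs radially to $v_0$ at time $-K$, follows the ray $(v_0,\theta)$, and returns radially at time $-T_n$. This changes the parallel transport by $O(\iint|F_{tr}|\,dv\,dt)$, the integral being over the enclosed strip. By the flux bound, the norm of this quantity in $L^2(S^3)$ is $O(R/K)$. The same holds for $A_n$.

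Along the new path, the two transports differ by at most a constant times the integral of $|A-A_n|$. On the first segment this is $O(R^{3/2}K^{-3/2})$ in $L^2(S^3)$. On the other two it is $o(1)$ in $L^2(dv_0\,d\theta)$, by \eqref{eq:inside} and because $\bv$ has the same $a$ as $A_n$. Thus $\|\psi-\psi_n\|_{L^2(dv\,d\theta)}\lesssim R^{-1}$ at time $-T_n$. Now \eqref{eq:Omega} and \eqref{eq:kick} give
\[
\Omega(-K)=\int r^{-\frac32}\la\xi,\psi_n\ra\,dx+O(R^{-1})\gtrsim\sigma^2 .\qedhere
\]
\end{proof}

\section{Ejection and radiation past time $t=-K$.}

Let $A$ be prepared. We estimate $h$ and $f$ for $-K\leq t\leq\sigma^{-4}$, $t<T_+$. We write $\|\cdot\|$ for the norm of $L^2(\cD(t))$, and measure the distance to $Q$ by
\[
\delta(t)=\sigma+\|\varrho^{-\frac32}h(t)\| .
\]
By \eqref{eq:energy} we have $\int_{\cC\cap\cD}\en\leq e^{-K^2/2}$ at all these times, so the contribution of $\cC$ is always negligible. Outside $\cC$ we have $\varrho\gtrsim\la t\ra$ for $t\leq0$. Gronwall's inequality then gives
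\begin{equation}\label{eq:past}
\|f(t)\|+\delta(t)\lesssim\sigma,\qquad t\leq0 .
\end{equation}

For later times we use an exact conservation law. In the rest frame $\partial_{t'}h_j=f_{0j}$, and \eqref{eq:YM} gives
\[
\partial_{t'}\big(\tfrac12|f|^2+V\big)=\partial_i\la f_{ij},f_{0j}\ra,\qquad V=\tfrac12\la F_Q^{\alpha\beta},[h_\alpha,h_\beta]\ra=O(\varrho^{-4}|h|^2).
\]
Integrate this over $\cD$ between the times $-K$ and $t$. On the lateral boundary, the flux of $f$ has the favorable sign and $|V|\lesssim R^{-1}\varrho^{-3}|h|^2$. The energy bound, \eqref{eq:hf} and \eqref{eq:past} give $\delta(t)\lesssim1+t_+$. Integrating $X(\varrho^{-3}|h|^2)$ over $\cD$ therefore bounds the lateral integral of $\varrho^{-3}|h|^2$ by $C(1+t_+)^2\lesssim R\sigma^2$. We conclude that
\begin{equation}\label{eq:basic}
\|f(t)\|\lesssim\sigma+\|\varrho^{-2}h(t)\|\lesssim\delta(t),\qquad\delta(t_2)\leq\delta(t_1)+C\int_{t_1}^{t_2}\|f\|\,dt .
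\end{equation}
In particular $\delta(t_2)\leq e^{C_0(t_2-t_1)}\delta(t_1)$ for $t_1\leq t_2$.

Finally, on the exterior region $\Gamma_s=\{|x-\ell s|>t-s\}$ we have $\varrho\gtrsim\la t-s\ra$ for $t\geq s$. So \eqref{eq:energy} yields
\begin{equation}\label{eq:exterior}
\int_{(\Gamma_s\cap\cD)(t)}\en\lesssim\delta(s)^2,\qquad t\geq s .
\end{equation}
The same bound holds for the flux through each cone $|x-\ell s|=t-s+c$, $c\geq0$.

Our bounds do not control derivatives of $h$. The following lemma recovers compactness from the Gauss law.

\begin{lem}\label{lem:compact}
Let $A_k$ be smooth solutions with $A_k(X)=0$ on regions exhausting $\R^{4+1}$. Assume that $\delta_k\to0$ and that $\delta_k^{-1}(h_k,f_k)$ is bounded in $L^\infty_{\loc}(\R;L^2_{\loc})$. Then a subsequence converges weakly in $L^2_{\loc}$, at every time, to $(z,d_Qz)$, where $z$ solves the linearized equation and $z(X)=0$.

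If $z=0$ and, for every $\Lambda$,
\begin{equation}\label{eq:ancient}
\lim_{s\to-\infty}\limsup_{k\to\infty}\ \delta_k^{-2}\int_{|x-\ell s|\leq\Lambda}\en_k(s)\,dx=0,
\end{equation}
then $\delta_k^{-1}h_k(t)\to0$ strongly in $L^2_{\loc}$ for every $t$.
\end{lem}

\begin{proof}
The quadratic terms in the equations are $O(\delta_k^2)$ in $L^1_{\loc}$, and the time derivatives of $\delta_k^{-1}(h_k,f_k)$ are locally bounded in $H^{-1}+L^1$. This proves the first assertion.

By \eqref{eq:energy}, the hypotheses also hold on the slices $t'=\text{const}$. For the second assertion we therefore work in the rest frame. We drop the primes and the index $k$, and write $E=\partial_th$. Let $B$ be a ball on which $F_Q$ is small in $L^2$, and let $t_0<t_1$. It suffices to show
\begin{equation}\label{eq:compact}
\|h(t_1)\|_{L^2(\frac12B)}\leq C\|h(t_0)\|_{L^2(B)}+o(\delta)
\end{equation}
with $C$ independent of $t_0,t_1$. Indeed, letting $t_0\to-\infty$ then gives strong convergence in $L^2_{\loc}(\R^{4+1})$. The bound on $Xh$ upgrades this to every time slice.

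By Uhlenbeck's theorem \cite{U2}, a connection with small curvature in $L^2(B)$ has a gauge in which it is divergence free, has zero normal component on $\partial B$, and is small in $L^4$. This gauge is unique up to a constant element of $G$. By the implicit function theorem it can be chosen to depend smoothly on parameters. After a time independent gauge change of both $A$ and $Q$, we may assume that $Q$ is in this gauge. Choose $g(t,x)$ so that the spatial part of
\[
\tilde A=gAg^{-1}-(dg)g^{-1}
\]
is in this gauge at each time. Put $\tilde h_j=\tilde A_j-Q_j$ and $\tilde E=gEg^{-1}$.

\smallskip
{\it Bounds.} We have $\partial_jg=gQ_j-\tilde A_jg+gh_j$. Pair this with $\partial_jg$. The gauge conditions allow us to subtract from $g$ its mean in the first two terms, so Sobolev's inequality gives $\|\nabla g\|_{L^2}\lesssim\|h\|_{L^2}$. Normalize the constant in $g$ so that
\begin{equation}\label{eq:g0}
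\|g(t_0)-1\|_{H^1}+\|\tilde h(t_0)\|_{L^2}\leq C\|h(t_0)\|_{L^2},
\end{equation}
and so that $\tilde A_0=-(\partial_tg)g^{-1}$ has mean zero at all times. The field
\[
\partial_t\tilde A_j=\tilde E_j+\partial_j\tilde A_0+[\tilde A_j,\tilde A_0]
\]
is orthogonal to all gradients, whence $\|\tilde A_0\|_{H^1}\lesssim\delta$. On $[t_0,t_1]$ it follows that $g-1$, and then $\tilde F-F_Q$, are $O(\delta)$ in $L^2$. The div--curl estimate gives $\|\tilde h\|_{H^1}=O(\delta)$.

\smallskip
{\it Convergence.} At each time $\delta^{-1}E\rightharpoonup0$, and $g\to1$ boundedly in measure, so $\delta^{-1}\tilde E\rightharpoonup0$. The orthogonality relation then forces $\delta^{-1}\tilde A_0\rightharpoonup0$ in $H^1$, and thus $\delta^{-1}\partial_t\tilde h\rightharpoonup0$. By Rellich's theorem,
\[
\tilde h(t_1)-\tilde h(t_0)=o(\delta)\quad\text{in }L^2(B).
\]
The Gauss law gives
\[
\Delta\tilde A_0=[\tilde A_j,\tilde E_j]-\partial_j[\tilde A_j,\tilde A_0].
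\]
Write $\tilde A_j=Q_j+\tilde h_j$ on the right. In $H^{-1}(B)$ the terms with $Q_j$ are $o(\delta)$ by compactness, and those with $\tilde h_j$ are $O(\delta^2)$. So $\tilde A_0=o(\delta)$ in $H^1(\frac12B)$ at each time. Finally,
\[
h=g^{-1}\tilde hg+g^{-1}D_Qg,\qquad\partial_t(g^{-1}D_Qg)=-g^{-1}(D_Q\tilde A_0)g .
\]
Dominated convergence in $t$ and \eqref{eq:g0} give \eqref{eq:compact}.
\end{proof}

Let $-\nu_*^2$ be the negative eigenvalue of $\cL$ closest to zero, and fix
\[
0<\gamma<\min\big(\mu/4,\ \nu_*\sqrt{1-|\ell|^2}\big).
\]
The excitation $\Omega(-K)$ has the same order $\sigma^2$ as the quadratic terms in \eqref{eq:S}. It wins nevertheless, because the cap $I$ is narrow.

\begin{lem}\label{lem:start}
Let $M\geq1$, let $\sigma$ be small in terms of $M$, and put $t_*=\mu^{-1}|\log\sigma|$. If $A$ is prepared and $T_+>t_*$, then $\delta(t)>M\sigma e^{\gamma t}$ for some $t\in[0,t_*]$.
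\end{lem}

\begin{proof}
Otherwise there is a sequence of prepared solutions with $\sigma\to0$ and $\delta(t)\leq M\sigma e^{\gamma t}$ on $[0,t_*]$. We may assume that the caps shrink to a point $\omega$, and that $\sigma^{-1}h\rightharpoonup z$ as in Lemma~\ref{lem:compact}.

\smallskip
{\it The limit vanishes.} The form $z$ is supported in $\{t+x\cdot\omega\geq0\}$, where $\varrho\gtrsim\la t\ra$ for $t\leq0$. By \eqref{eq:past}, $d_Qz$ and $\varrho^{-3/2}z$ are bounded in $L^2$ for $t\leq0$. For large negative $t$, in the exterior gauge, $d_Qz$ therefore solves the free Maxwell evolution with a source in $L^1_tL^2_x$. As $t\to-\infty$ it approaches, in $L^2$, the sum of a static field and of half waves $e^{\pm it|\nabla|}\phi_\pm$.

The $L^2$ norm of each of these on $\{x\cdot\omega\geq|t|\}$ tends to zero. For the half waves we may assume $\hat\phi_\pm\in C_c^\infty(\R^4\setminus\{0\})$, and use the pointwise bound $|t|^{-3/2}\la r-|t|\ra^{-10}$. Hence
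\[
\|d_Qz\|_{L^2}+\|\varrho^{-2}z\|_{L^2}\to0\quad\text{as }t\to-\infty .
\]
Now use the linear version of \eqref{eq:energy}, with $\varrho^{-4}$ in place of $\varrho^{-3}$ in $\en$. Its error term is integrable at $t=-\infty$, so $z=0$. Condition \eqref{eq:ancient} holds since $\en$ is negligible in $\cC$. By Lemma~\ref{lem:compact}, $h=o(\sigma)$ in $L^2_{\loc}$.

\smallskip
{\it The variation of $\Omega$.} Let $n(t)=\|e^{-\mu v}h(t)\|$. Since $Xv\geq1-|\ell|$, we have $n'\leq-cn+C\delta(t)$, and hence
\[
n(t)\lesssim Re^{-c(t+K)}+M\sigma e^{\gamma t_+}.
\]
By \eqref{eq:Z} and \eqref{eq:S}, up to exponentially small terms containing $\chi'$,
\[
|\Omega(t_*)-\Omega(-K)|\lesssim\int_{-K}^{t_*}\!\!\int\chi\,\varrho^{-\frac32}e^{-\mu v}\cdot e^{-\mu v}|h|\,\big(e^{-\mu v}|h|+|f|\big)\,dx\,dt .
\]
The weight $\chi\varrho^{-3/2}e^{-\mu v}$ is $O(\la t\ra^{-3/2})$ for $t\leq0$ and $O(e^{-\mu t})$ for $t\geq0$. The first term in the bound for $n$ contributes $O(R^2K^{-3/2})=o(\sigma^2)$. Apart from this, the complement of a large compact set contributes an arbitrarily small multiple of $\sigma^2$. A fixed compact set contributes $o(\sigma^2)$ by the first step.

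Thus $\Omega(t_*)\gtrsim\sigma^2$. But \eqref{eq:Z} gives $|\Omega(t_*)|\lesssim e^{-3\mu t_*}=\sigma^3$, a contradiction.
\end{proof}

Call $\tau\geq0$ a {\it record} if
\[
\delta(s)\leq e^{-\gamma(\tau-s)}\delta(\tau)\quad\text{for }0\leq s\leq\tau .
\]
If $\tau$ is a record and $\delta(\tau)\leq1$, then $\tau\leq\gamma^{-1}|\log\sigma|$. Let
\[
\Sigma_\tau(t)=\{x:\ 0\leq|x-\ell\tau|-(t-\tau)\leq1\}.
\]
In part (ii) of the following ejection lemma there is no upper restriction on $t$ other than $t<T_+$.

\begin{lem}\label{lem:eject}
There is $M$, independent of $\sigma$, with the following property. Let $A$ be prepared, and let $\tau$ be a record with $M\sigma\leq\delta(\tau)\leq M^{-1}$.

(i) If $T_+>\tau+M$, there is a record $\tilde\tau\in[\tau,\tau+M]$ with $\delta(\tilde\tau)\geq2\delta(\tau)$.

(ii) If $\tau+\delta(\tau)^{-4}\leq t<T_+$, then
\[
\int_{\Sigma_\tau(t)}|F|\,dx\geq M^{-1}\delta(\tau)(t-\tau)^{\frac32}.
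\]
\end{lem}

\begin{proof}
Suppose that for each $M=k$ there is a counterexample $A_k,\sigma_k,\tau_k$, and let $\delta_k$ be the value of $\delta$ at $\tau_k$. Then $\delta_k\to0$, $\sigma_k/\delta_k\to0$ and $T_+-\tau_k\to\infty$. By \eqref{eq:past} and \eqref{eq:basic}, also $\tau_k\to\infty$. Translate $(\tau_k,\ell\tau_k)$ to the origin, which leaves $Q$ unchanged. The record property and \eqref{eq:basic} show that Lemma~\ref{lem:compact} applies and that \eqref{eq:ancient} holds. Let $z$ be the limit.

\smallskip
{\it The limit does not vanish.} If $z=0$, then $h_k(t)=o(\delta_k)$ in $L^2_{\loc}$. Since $\|\varrho^{-3/2}h_k\|=O(\delta_k)$, this gives $\|\varrho^{-2}h_k(t)\|=o(\delta_k)$. By \eqref{eq:basic}, $\|f_k(t)\|=o(\delta_k)$ for every $t$. The second inequality in \eqref{eq:basic} on $[-1,0]$ then yields $\delta_k\leq e^{-\gamma}\delta_k+o(\delta_k)$, which is absurd.

\smallskip
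{\it The limit is a sum of growing modes.} A point with $|x|\geq t$ lies in the closure of $\Gamma_s$ for $s=-\frac12(|x|-t)$. Use \eqref{eq:exterior} if $t\geq s$, and the record property alone if $t<s$. We find that the $L^2$ norm of $z$ on the unit cube around this point is $O(\varrho^{3/2}e^{-\gamma(|x|-t)/2})$.

For $t'\leq0$ we have $|x|-t\gtrsim r'+|t'|$. So the $L^2$ norm of $z$ on the slab $j-1\leq t'\leq j$ decays exponentially as $j\to-\infty$. By the linearized Gauss law, the covariant divergence of $z$ in the rest frame is independent of $t'$, and hence zero. Therefore $\partial_{t'}^2z+\cL z=0$. The spectral theorem and the exponential decay imply
\[
z=\sum_je^{\nu_jt'}Y_j,\qquad\cL Y_j=-\nu_j^2Y_j,
\]
a finite non-empty sum with distinct $\nu_j\geq\nu_*$ and $Y_j\neq0$. This holds for $t'\leq0$, and then everywhere by uniqueness.

\smallskip
{\it Proof of (i).} By the choice of $\gamma$ there is $\Lambda>0$ with $\|\varrho^{-3/2}z(\Lambda)\|_{L^2}>2e^{\gamma\Lambda}$. By weak lower semicontinuity, $\delta(\Lambda)\geq2e^{\gamma\Lambda}\delta_k$ for large $k$. A maximum point of $e^{-\gamma t}\delta(t)$ on $[0,\Lambda]$ is then the required record. So (i) holds for $A_k$ when $k$ is large.

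\smallskip
{\it Proof of (ii).} Let $\kappa(\theta)$ and $\theta'(\theta)$ now denote the limits of $r'/r$ and $x'/r'$ along the outgoing ray. By Lemma~\ref{lem:modes}, as $t\to\infty$ the angular part of $r^{3/2}(d_Qz)(L_-,\cdot)$ converges, uniformly for $u\in[-1,0]$, to the angular part $\beta(u,\theta)$ of
\[
2\kappa^{-\frac52}\sum_j\nu_je^{\nu_ju/\kappa}\,Y_j^\infty(\theta').
\]
This covector annihilates $L_+$ and $X$, and it does not vanish identically. Hence $\beta\not\equiv0$, and we can fix a smooth $b$ with $\iint\la\beta,b\ra\,du\,d\theta=3$.

Apply Lemma~\ref{lem:transport} to $A_k$ on the shell $-1\leq u\leq0$, with $\psi=b$ at a large time $\Lambda$. For fixed $\Lambda$ and large $k$ we have $N\lesssim1$ and $P_{f_k}(\Lambda)\geq2\delta_k$. Here constants may depend on $b$, but not on $\Lambda$ or $k$.

Up to time $\delta_k^{-4}\ll\sigma_k^{-4}$, the bounds \eqref{eq:exterior} and \eqref{eq:hf} give
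\[
\big\||f_k|_+\big\|_{L^2_tL^2_x}\lesssim\delta_k,\qquad\|J(t)\|_{L^2_x}\lesssim t^{-\frac52}\delta_k
\]
on the shell. If $\Lambda$ is large, \eqref{eq:transport} therefore gives $P_{f_k}(\delta_k^{-4})\geq\delta_k$. At this time $|P_{F_Q}|\lesssim\delta_k^{10}$.

From here on we apply \eqref{eq:transport} to $F_k$, which needs no closeness to $Q$. It gives
\[
P_{F_k}(t)\geq\delta_k-C\delta_k^{\frac43}\geq\tfrac12\delta_k
\]
for all $t\geq\delta_k^{-4}$ in the interval of existence. Since $\psi$ is bounded, (ii) holds for $A_k$ when $k$ is large. This contradicts the choice of $A_k$.
\end{proof}

We can now combine the two sections. The essential point is that the constant $c$ below does not depend on $\sigma$.

\begin{prop}\label{prop:key}
There is $c=c(Q,E_0)>0$ with the following property. Let $A_n$, $\sigma$, $n$ and $U$ be as in Proposition~\ref{prop:prepare}, with $\sigma$ sufficiently small. Then there is $M_1<\infty$ such that every solution with data in $U$ at time $-T_n$ satisfies
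\begin{equation}\label{eq:keya}
\int_{|x|\leq|t|+R}\min(|F|,M_1)^2\,dx\geq c,\qquad-T_n\leq t<T_+,
\end{equation}
and, for every cap $I'\subset S^3$ with $|I'|\leq c$,
\begin{equation}\label{eq:keyb}
\int_{|t-r|\leq R,\ \theta\notin I'}|F|^2\,dx\geq c,\qquad M_1\leq t<T_+ .
\end{equation}
\end{prop}

\begin{proof}
By (W) it suffices to treat smooth data. The energy of $A_n$ in $\{r\leq|t|\}$ increases backwards in time, and at $t=-K$ it is close to the energy of $Q$. Take $M_1$ larger than the maximum of $|F_n|$ on this cone. Then \eqref{eq:early} gives \eqref{eq:keya} for $t\leq-K$. We may therefore assume that $T_+>-K$, so that $A$ is prepared.

Let $M$ be as in Lemma~\ref{lem:eject}, increased so that $\delta(t)<M\sigma$ for $t\leq0$. Fix $\delta_0>0$ independent of $\sigma$, and put $\delta_1=e^{C_0M}\delta_0$. We choose $\delta_0$ so small that $\delta_1\leq M^{-1}$ and that, by \eqref{eq:basic}, $\delta(t)\leq\delta_1$ implies \eqref{eq:keya} at time $t$. For the latter we compare $F$ with $F_Q$ on a fixed ball around $\ell t$, taking $M_1\geq\|F_Q\|_{L^\infty}$.

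The first time at which $\delta(t)=M\sigma e^{\gamma t}$ is a record. By Lemma~\ref{lem:start}, unless the solution has ceased to exist, it occurs before $t_*$, and so with $\delta\leq M\sigma^{3/4}<\delta_0$. Starting from it, we apply Lemma~\ref{lem:eject}(i) until a record $\tau$ with $\delta(\tau)\geq\delta_0$ is reached.

If blow up interrupts this procedure, then $T_+\lesssim|\log\sigma|$ and $\delta(t)\leq\delta_1$ on $[-K,T_+)$. In this case \eqref{eq:keya} holds, and \eqref{eq:keyb} is empty for large $M_1$. Otherwise
\[
\delta_0\leq\delta(\tau)\leq\delta_1,\qquad\tau\sim|\log\sigma|,
\]
and \eqref{eq:keya} holds for $t\leq\tau$. Two ranges of times remain.

\smallskip
{\it The range $\tau\leq t\leq\tau+\delta_0^{-4}$.} The connection $Q_0$ is not flat, and it is real analytic on $S^4$ in suitable gauges. So its curvature vanishes only to finite order at the point at infinity. We can thus fix $\Lambda$, and then $\Lambda'$, both independent of $\sigma$, such that the $L^2$ norm of $F_Q$ on
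\[
2(\delta_0^{-4}+\Lambda)\leq|x-\ell t|\leq\Lambda'
\]
is much larger than $e^{-\gamma\Lambda}$. For the times in question this annulus lies in $\Gamma_{\tau-\Lambda}\cap\cD$. By \eqref{eq:exterior} and the record property, the $L^2$ norm of $f$ on it is $O(e^{-\gamma\Lambda})$. This gives \eqref{eq:keya}.

\smallskip
{\it The range $t\geq\tau+\delta_0^{-4}$.} By Lemma~\ref{lem:eject}(ii),
\[
\int_{\Sigma_\tau(t)}|F|\,dx\geq M^{-1}\delta_0(t-\tau)^{\frac32}.
\]
The shell has volume $O((t-\tau)^3)$ and lies in $\{|t-r|\leq R\}$. Replacing $|F|$ by $\min(|F|,M_1)$ lowers the integral by at most $2E_0/M_1$, so Cauchy--Schwarz gives \eqref{eq:keya}. For $t\geq M_1$ with $M_1$ large, the part of the shell with $\theta\in I'$ has volume $O(ct^3)$, and contributes $O(c^{1/2}t^{3/2})$ to the integral. If $c$ is small, Cauchy--Schwarz on the remaining part gives \eqref{eq:keyb}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

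For $\bu\in\cH$ and $k\in\mathbb N$ define
\[
m_k(\bu)=
\begin{cases}
\displaystyle\sup_{M\in\mathbb N}\ \liminf_{t\to T_+}\ \sup_{x_0}\int_{|x-x_0|\leq1/k}\min(|F|,M)^2\,dx,&T_+(\bu)<\infty,\\[3mm]
\displaystyle\sup_{M\in\mathbb N}\ \liminf_{t\to\infty}\int_{k\leq t-|x|\leq M}|F|^2\,dx,&T_+(\bu)=\infty .
\end{cases}
\]
The first expression measures energy which lies in a small ball at the blow up time without taking part in the blow up. The second measures energy which is radiated late.

We claim that $m_k(\bu)\to0$ as $k\to\infty$. The sequence is non-increasing, so otherwise $m_k(\bu)>2\eps>0$ for all $k$. If $T_+=\infty$, this gives arbitrarily many disjoint shells with $\int|F|^2>2\eps$ at a common late time, contradicting energy conservation.

If $T_+<\infty$, choose $k_j$ and $M_j$ inductively so that the lower limit for $(k_j,M_j)$ exceeds $2\eps$, and $|B_{1/k_i}|M_j^2\leq2^{-i}\eps$ for $j<i$. Given $J$, at a time close to $T_+$ we obtain corresponding balls $B_1,\dots,B_J$. The disjoint sets $B_j\setminus\bigcup_{i>j}B_i$ each carry $\int|F|^2\geq\eps$. For large $J$ this again contradicts energy conservation, and the claim is proved.

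By (W), the lower limits may be taken along rational times. Hence $m_k$, $T_+$ and the indicator function of $\{T_+=\infty\}$ are Borel functions on $\cH$. For countably many Borel functions on a Polish space, there is a dense $G_\delta$ set to which all of them restrict continuously \cite[Theorem 8.38]{Ke}. Let $\cG$ be such a set.

Suppose that $\bu\in\cG$ has an unstable bubble $Q$, with associated $\bu_n,t_n,x_n,r_n$. The rescaled and gauge transformed solutions $A_n$ satisfy the hypotheses of Proposition~\ref{prop:prepare}, with $T_n=t_n/r_n$ and a suitable $E_0$. Let $c$ be given by Proposition~\ref{prop:key}, and fix $k$ with $m_k(\bu)<c$. Choose an open neighborhood $\mathcal N$ of $\bu$ such that all $\bw\in\mathcal N\cap\cG$ satisfy
\begin{equation}\label{eq:small}
m_k(\bw)<c,
\end{equation}
as well as $|T_+(\bw)-T_+(\bu)|<\frac1{2k}$ if $T_+(\bu)<\infty$, and $T_+(\bw)=\infty$ if $T_+(\bu)=\infty$.

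Translations, scalings and smooth gauge transformations are homeomorphisms of $\cH$ which preserve the $L^2$ distance between electric fields. So in the original variables $\bv$ differs from $\bu_n$ only in $e$, by $O(\sigma)$ in $L^2$. Fix $\sigma$ so small that $\bv\in\mathcal N$ for all large $n$. This also fixes $R$. For such $n$ we can pick
\[
\bw\in U\cap\mathcal N\cap\cG,
\]
since $\cG$ is dense. We show that $m_k(\bw)\geq c$ if $n$ is large.

\smallskip
{\it The case $T_+(\bu)<\infty$.} Here $r_n\to0$ and $t_n\to T_+(\bu)$. In the original variables \eqref{eq:keya} reads
\[
\int_{|x-x_n|\leq|t-t_n|+Rr_n}\min(|F|,r_n^{-2}M_1)^2\,dx\geq c .
\]
If $n$ is large and $t$ is close to $T_+(\bw)$, the radius of this ball is less than $1/k$. Hence $m_k(\bw)\geq c$.

\smallskip
{\it The case $T_+(\bu)=\infty$.} At time $t_n$, the solution with data $\bu_n$ has a fixed amount of energy within distance $O(r_n)$ of $x_n$. The curvatures of the $\bu_n$ converge in $L^2$, so finite speed of propagation gives $|x_n|\leq t_n+O(r_n)+O(1)$. Passing to a subsequence, $x_n/t_n\to p$ with $|p|\leq1$.

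Let $I'$ be the cap of measure $c$ centered at $p/|p|$, or at any point if $p=0$. Then there is $c'>0$ such that $t_n-x_n\cdot\theta\geq c't_n$ for $\theta\notin I'$ and large $n$. In the original variables, the points of the region in \eqref{eq:keyb} satisfy
\[
t-|x|=t_n-x_n\cdot\theta+O(Rr_n)+o(1)\qquad\text{as }t\to\infty .
\]
Since $r_n=o(t_n)$ and $t_n\to\infty$, for large $n$ this region is eventually contained in $\{k\leq t-|x|\leq3t_n\}$. Hence $m_k(\bw)\geq c$.

\smallskip
In both cases we have contradicted \eqref{eq:small}. So every bubble of $\bu\in\cG$ is stable. For $G=SU(2)$ or $SU(3)$, stable solitons are Lorentz transforms of instantons by \cite{BL}, and the remaining assertion follows from (D). This proves Theorem~\ref{thm:main}. \qed

\end{document}
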